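\documentclass[12pt]{amsart}
\usepackage{fullpage,url,amssymb,enumitem,colonequals}
\usepackage{hyperref}

\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\GL}{GL}
\newcommand{\ideal}[1]{\langle #1\rangle}
\newcommand{\slantsf}[1]{\textsl{\textsf{#1}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Monodromy of Fano problems for arbitrary families of planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

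\begin{abstract}
Let $Y$ be an irreducible family of $r$-planes in $\PP^n$, over an algebraically closed field of any characteristic. Suppose that the members of $Y$ on a general complete intersection, other than a single quadric, form a nonempty finite reduced scheme. We prove that their monodromy group is the full symmetric group, with exactly two kinds of exceptions: the classical problems with groups $W(E_6)$ and $W(D_{2r+3})$, and the problems that fiber over a problem about smaller planes. When $Y$ is the whole Grassmannian, this confirms an expectation of Hashimoto and Kadets and determines every Fano monodromy group in every characteristic.
\end{abstract}

\maketitle

\section{Introduction}\label{S:introduction}

This paper concerns the linear spaces that lie on a general complete intersection and belong to a prescribed family. Fix an algebraically closed field $K$ of arbitrary characteristic and a multidegree $[d]=(d_1,\dots,d_s)$ with all $d_i\geqslant 2$. Let $M$ be the vector space of tuples $f=(f_1,\dots,f_s)$ of forms of these degrees on $\PP^n$. Vanishing on an $r$-plane imposes $h(r+1)$ conditions on $f$, where
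\[h(j)\colonequals\sum_{i=1}^s\binom{d_i+j-1}{d_i}.\]
Given an integral closed subvariety $Y\subset\G(r,n)$ of dimension $h(r+1)$, put
\[I_Y\colonequals\{(\Lambda,f)\in Y\times M : f|_\Lambda=0\}.\]
We call $Y$ a \slantsf{Fano family} if the projection $\pi\colon I_Y\to M$ is dominant and generically \'etale. In characteristic zero this says only that a general complete intersection of type $[d]$ contains a member of $Y$. We write $N(Y)$ for the degree of $\pi$ and $G_Y\subset S_{N(Y)}$ for its monodromy group.

The case $Y=\G(r,n)$ is a \slantsf{Fano problem} in the sense of Hashimoto and Kadets. They proved that its monodromy group contains the alternating group, apart from cubic surfaces and intersections of two quadrics \cite[Theorem~1.1]{HK}, and they expected it to be the symmetric group.

There are two evident reasons for $G_Y$ to be small. We call $Y$ \slantsf{classical} if $[d]=(3)$ and $Y$ consists of all lines in a $\PP^3\subset\PP^n$, or if $[d]=(2,2)$, $r\geqslant1$, and $Y$ consists of all $r$-planes in a $\PP^{2r+2}\subset\PP^n$. We call $Y$ \slantsf{decomposable} if, for some $0\leqslant m<r$, there is an integral closed subvariety $Y_0\subset\G(m,n)$ of dimension at most $h(m+1)$ such that every member of $Y$ contains a member of $Y_0$. For instance, the lines on a hypersurface that meet a fixed curve can be sorted by the point at which they meet it. Our main theorem says that there is no other reason.

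\begin{theorem}[Main Theorem]\label{main}
Suppose $[d]\neq(2)$, and let $Y$ be a Fano family. Then exactly one of the following holds.
\begin{enumerate}
\item The family $Y$ is classical, and $G_Y$ is $W(E_6)$ for $[d]=(3)$ and $W(D_{2r+3})$ for $[d]=(2,2)$.
\item The family $Y$ is decomposable, and $G_Y$ is imprimitive.
\item The group $G_Y$ is the symmetric group $S_{N(Y)}$.
\end{enumerate}
\end{theorem}

Taking $Y=\G(r,n)$ completes the list of Fano monodromy groups.

\begin{corollary}\label{grassmannian}
Suppose $r\geqslant1$, $[d]\neq(2)$, and $(r+1)(n-r)=h(r+1)$. In every characteristic, the monodromy group of the $r$-planes on a complete intersection of type $[d]$ in $\PP^n$ is $W(E_6)$ if $([d],n,r)=((3),3,1)$, is $W(D_{2r+3})$ if $[d]=(2,2)$, and is the full symmetric group otherwise.
\end{corollary}

No Fano problem is lost by excluding $[d]=(2)$ here, since under these numerical conditions a smooth quadric contains no $r$-planes. The theorem also applies to complete intersections in other ambient varieties.

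\begin{corollary}\label{ambient}
Suppose $[d]\neq(2)$. Let $Y\subset\G(r,n)$ be integral, closed, of dimension $h(r+1)$, and not classical. Assume one of the following.
\begin{enumerate}
\item An algebraic subgroup of $\GL_{n+1}$ acts transitively on $Y$, and the stabilizer of a member $\PP(W)$ acts irreducibly on $W$.
\item We have $r=1$, and $Y$ is a component of the variety of lines on a subvariety $X\subset\PP^n$. Some member of $Y$ lies in the smooth locus of $X$ and has globally generated normal bundle in $X$.
\end{enumerate}
Then $Y$ is a Fano family and $G_Y=S_{N(Y)}$.
\end{corollary}

The first case covers the isotropic planes of a symplectic or nondegenerate quadratic form, and each connected family of all $r$-planes on a Segre variety or on a Grassmannian in its Pl\"ucker embedding.

For a decomposable family we show that $Y_0$ is again a Fano family, and that containment defines a dominant rational map $\rho\colon Y\dashrightarrow Y_0$. Usually the monodromy is as large as this map allows.

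\begin{theorem}\label{wreath}
Suppose $[d]\neq(2),(2,2)$. Let $Y$ be a decomposable Fano family, and choose $Y_0\subset\G(m,n)$ with $m$ maximal. If the geometric generic fiber of $\rho$ is irreducible, then $G_Y=S_{N(Y)/N(Y_0)}\wr G_{Y_0}$.
\end{theorem}

This gives the monodromy for every Schubert variety $Y$ in these multidegrees (Example~\ref{schubert}).

Over $\mathbb{C}$, Harris \cite{Harris} treated the lines on a hypersurface of degree $2n-3$ in $\PP^n$. For $n\geqslant4$ he obtained the symmetric group by proving double transitivity and exhibiting a hypersurface with a single double line, and we follow this plan. Hashimoto and Kadets \cite{HK} replaced the second step by higher transitivity and the classification of finite simple groups. They also obtained $W(D_{2r+3})$ in characteristic different from $2$. Yahl \cite{Yahl} found double planes by certified computation, and so proved Corollary~\ref{grassmannian} over $\mathbb{C}$ for the remaining problems with fewer than $75{,}000$ solutions; see also the survey \cite{SY}. For $r=0$ in characteristic zero, Theorem~\ref{main} is a form of the uniform position theorem. Its shape is similar to that of Esterov's theorem on sparse polynomial systems \cite{Esterov}.

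Since $Y$ is arbitrary, we cannot write down a complete intersection with a double plane. We use instead an inequality for the tangent space of $Y$ (Proposition~\ref{key}), proved with a filtration of Harder--Narasimhan type. It controls both the intersections between planes and the ramification of $\pi$, and its cases of equality account for the two classical problems. The proof uses neither the classification of finite simple groups nor a computer.

The hypothesis $[d]\neq(2)$ cannot be dropped. The lines on a smooth quadric threefold do not all meet a curve, yet those on a second quadric are the $16$ lines of a del Pezzo surface. We do not classify the groups that occur for a single quadric.

Section~\ref{S:setup} fixes notation and describes the argument. Sections~\ref{S:numerology} and~\ref{S:jacobian} contain the linear algebra. Double transitivity is proved in Section~\ref{S:double} and a transposition is produced in Section~\ref{S:transposition}. Section~\ref{S:main} deduces the results above, except for the two Weyl groups, which are computed in Section~\ref{S:classical}.

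\section{Setup and strategy of the proof}\label{S:setup}

From now on $[d]\neq(2)$. Put $k=r+1$, and identify $r$-planes with $k$-dimensional subspaces $W$ of an $(n+1)$-dimensional space $V$. A \slantsf{solution} of $f\in M$ is a point $W\in Y$ with $f|_W=0$. It is \slantsf{simple} if $\pi$ is \'etale at $(W,f)$. The variety $I_Y$ is a vector bundle over $Y$, so it is integral of dimension $\dim M$, and $G_Y$ is transitive.

For any vector space $W$ let
\[E(W)\colonequals\bigoplus_i\Sym^{d_i}W^*,\qquad E'(W)\colonequals\bigoplus_i\Sym^{d_i-1}W^*.\]
Thus $M=E(V)$ and $\dim E(W)=h(\dim W)$. For subspaces $U_1,\dots,U_l\subset W^*$, let $\ideal{U_1\cdots U_l}\subset E(W)$ be the space of tuples whose entries lie in the ideal generated by $U_1\cdots U_l$. For $A\subset W$ we have $E(W)/\ideal{A^\perp}=E(A)$.

Given $W\subset V$, put $Q=V/W$ and $L=\Hom(Q,E'(W))$. An element $g\in L$ defines a linear map
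\[\Hom(W,Q)=W^*\otimes Q\longrightarrow E(W),\qquad g\cdot(u\otimes q)=u\,g(q).\]
Writing $U_v\colonequals(\ker v)^\perp\subset W^*$ for a linear map $v$ on $W$, we have
\begin{equation}\label{Lv}
L\cdot v=\ideal{U_v}.
\end{equation}
Let $M_W\subset M$ consist of the tuples vanishing on $W$. The formula $g_f(q)=(\partial_qf)|_W$ defines a linear surjection $M_W\to L$, $f\mapsto g_f$. The derivative at $W$ of the equations for a solution is $v\mapsto g_f\cdot v$. Hence $W$ is simple if and only if $Y$ is smooth at $W$ and $g_f$ maps $T_WY\subset\Hom(W,Q)$ bijectively to $E(W)$.

Let $W'$ be a second $k$-dimensional subspace, and let $A=W\cap W'$ have dimension $j$. In suitable coordinates $W$ and $W'$ are coordinate subspaces, and inspecting monomials gives the following facts. Two elements of $E(W)$ and $E(W')$ that agree on $A$ extend to a common element of $M$. The space $M_{W,W'}\colonequals M_W\cap M_{W'}$ has codimension $2h(k)-h(j)$, and its image in $L$ is
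\begin{equation}\label{Lprime}
L'=\{g\in L: g(q)|_A=0\text{ for all }q\in(W+W')/W\}.
\end{equation}

We count dimensions using generic points. Points have coordinates in a fixed algebraically closed field $\Omega$ of infinite transcendence degree over $K$. We write $\td(x)$ and $\td(x/y)$ for the transcendence degrees of $K(x)/K$ and $K(x,y)/K(y)$. The \slantsf{locus of $x$ over $y$} is the smallest closed subvariety that is defined over $\overline{K(y)}$ and contains $x$. It is irreducible of dimension $\td(x/y)$ and smooth at $x$.

The following is Harris's criterion \cite[Section~II.3]{Harris}, in a form valid in all characteristics.

\begin{lemma}\label{henselian}
Let $Y$ be a Fano family. Suppose that $\pi^{-1}(f)$ is finite and has length two at a smooth point $W$ of $Y$. Let $\calO$ be the strict henselization of $M$ at $f$. Then the connected component of $I_Y\times_M\Spec\calO$ through $(W,f)$ is integral of degree two over $\calO$. If all other solutions of $f$ are simple, then $G_Y$ contains a transposition.
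\end{lemma}
\begin{proof}
The proper map $\pi$ is finite near $f$, so the base change is a disjoint union of local schemes, one for each solution. Near $(W,f)$ the map $\pi$ is a quasi-finite map of smooth varieties of equal dimension, hence flat. The corresponding local scheme is therefore regular of degree two. Its generic fiber is a separable quadratic field extension. Simple solutions give copies of $\Spec\calO$. If all other solutions are simple, a Galois automorphism that is nontrivial on the quadratic extension thus acts as a transposition.
\end{proof}

Suppose $Y$ is neither classical nor decomposable. We will show that the solutions of a generic $f$ are pairwise disjoint planes, which gives double transitivity. We then take $(W,f)$ generic in a carefully chosen component of the ramification divisor of $\pi$, and verify the hypotheses of Lemma~\ref{henselian}.

\section{Numerology of tangent spaces}\label{S:numerology}

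In this section $W$ and $Q$ are finite-dimensional vector spaces over an algebraically closed field, $\dim W=k\geqslant1$, and $T\subset\Hom(W,Q)$ is a linear subspace. For $A\subset W$, let $T|_A$ and $T^A$ be the image and the kernel of the restriction map $T\to\Hom(A,Q)$. Put
\[\varphi(A)\colonequals\dim T|_A,\qquad\sigma(A)\colonequals\varphi(A)-h(\dim A).\]
We call $T$ \slantsf{balanced} if $\sigma(W)=0$ and $\sigma(A)\geqslant0$ for all $A$. We call $A$ \slantsf{tight} if $\sigma(A)=0$. If some $g\in L$ maps $T$ bijectively to $E(W)$, then it maps each $T|_A$ onto $E(A)$, so $T$ is balanced.

\begin{lemma}\label{convex}
The function $h(j)-j^2$ is convex on the integers $j\geqslant0$. If it is affine on an interval $[j_1,j_2]$ with $j_2-j_1\geqslant2$, then either $[d]=(2,2)$, or $[d]=(3)$ and $[j_1,j_2]=[0,2]$. In particular $h$ is strictly convex, and $h(j)<jh(k)/k$ for $0<j<k$.
\end{lemma}
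\begin{proof}
For $j\geqslant1$ we have
\[h(j+1)-2h(j)+h(j-1)=\sum_i\binom{d_i+j-2}{d_i-2}\geqslant\sum_i(d_i-1)\geqslant2.\]
The left side equals $2$ only if $[d]=(2,2)$, or if $[d]=(3)$ and $j=1$. The last assertion uses $h(0)=0$.
\end{proof}

\begin{lemma}\label{chain}
The tight subspaces of a balanced $T$ are totally ordered by inclusion.
\end{lemma}
\begin{proof}
Since $T^{A+B}=T^A\cap T^B$ and $T^A+T^B\subset T^{A\cap B}$, we have
\begin{equation}\label{submodular}
\varphi(A)+\varphi(B)\geqslant\varphi(A+B)+\varphi(A\cap B).
\end{equation}
If $A$ and $B$ are tight and neither contains the other, this contradicts the strict convexity of $h$.
\end{proof}

A \slantsf{step} of a balanced $T$ is a pair $F_1\subsetneq F_2$ of consecutive tight subspaces. We call the step \slantsf{exceptional} if
\begin{itemize}
\item $\dim F_2/F_1\geqslant2$ and $T^{F_1}|_{F_2}=\Hom(F_2/F_1,Q_0)$ for some subspace $Q_0\subset Q$, and
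\item either $[d]=(2,2)$, or $[d]=(3)$, $F_1=0$ and $\dim F_2=2$.
\end{itemize}
Tightness then gives $\dim Q_0=\dim F_1+\dim F_2+1$ for $[d]=(2,2)$, and $\dim Q_0=2$ for $[d]=(3)$.

\begin{lemma}\label{average}
Let $\Gamma$ be an irreducible family of subspaces of a vector space $B$, and let $\mu\geqslant0$. Suppose that for each subspace $P\subset B^*$, a general $A\in\Gamma$ satisfies $\dim P|_A\geqslant\mu\dim P$. Then the same is true for each subspace $P\subset\Hom(B,Q)$.

The hypothesis holds if $\Gamma$ consists of all subspaces of dimension $j$, where $0<j<\dim B$, and $\mu=j/\dim B$. In that case equality for $P$ implies $P=\Hom(B,Q_0)$ for some $Q_0\subset Q$.
\end{lemma}
\begin{proof}
A complete flag in $Q$ filters $P$, with graded pieces $P_l\subset B^*$. The graded pieces of $P|_A$ contain the spaces $P_l|_A$. Summing over $l$ gives the first claim.

For the second, put $a=\dim B$. Then $\dim P_l|_A=\min(j,\dim P_l)\geqslant\mu\dim P_l$, with equality only if $P_l$ is $0$ or $B^*$. So equality for $P$ forces every graded piece, for every flag, to be $0$ or $B^*$. Let $Q_0$ be the largest subspace with $\Hom(B,Q_0)\subset P$. Passing to $Q/Q_0$, we may assume $Q_0=0$, and must show $P=0$. Otherwise take a nonzero $v\in P$ of minimal rank $b$. A flag through $\im v$ shows that $P\cap\Hom(B,\im v)$ has dimension at least $a$. This space meets the cone of maps of rank less than $b$ only at $0$, and that cone has codimension $a-b+1$ in $\Hom(B,\im v)$. Hence $b=1$ and $\Hom(B,\im v)\subset P$, contradicting $Q_0=0$.
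\end{proof}

\begin{proposition}\label{key}
Let $T$ be balanced, let $\Gamma$ be an irreducible closed family of $j$-dimensional subspaces of $W$, and let $A\in\Gamma$ be general. Then
\[\sigma(A)\geqslant\dim\Gamma.\]
If $\sigma(A)=\dim\Gamma>0$, then there is an exceptional step $(F_1,F_2)$ such that $\Gamma$ consists of all $j$-dimensional subspaces between $F_1$ and $F_2$.
\end{proposition}
\begin{proof}
For $B\subset W$, let $t(B)$ be the dimension of $A\cap B$ for general $A\in\Gamma$. Construct a flag $0=B_0\subsetneq B_1\subsetneq\dots\subsetneq B_l=W$ by choosing $B_i$ to maximize
\[\mu_i\colonequals\frac{t(B_i)-t(B_{i-1})}{\dim B_i-\dim B_{i-1}},\]
and to have the largest dimension among the maximizers. Then $1\geqslant\mu_1>\dots>\mu_l\geqslant0$. Write
\[k_i=\dim B_i,\qquad t_i=t(B_i),\qquad j_i=t_i-t_{i-1},\qquad b_i=k_i-t_i.\]
The $b_i$ are nondecreasing. Choosing the spaces $A\cap B_i$ one after another shows that
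\begin{equation}\label{cell}
\dim\Gamma\leqslant\sum_ij_ib_i.
\end{equation}

Let $A_i$ be the image of $A\cap B_i$ in $B_i/B_{i-1}$; it has dimension $j_i=\mu_i(k_i-k_{i-1})$. By the choice of $B_i$, each subspace $C\subset B_i/B_{i-1}$ satisfies $\dim(A_i\cap C)\leqslant\mu_i\dim C$ for general $A$. Equivalently, $\dim C^\perp|_{A_i}\geqslant\mu_i\dim C^\perp$. So Lemma~\ref{average} applies to $T_i\colonequals T^{B_{i-1}}|_{B_i}\subset\Hom(B_i/B_{i-1},Q)$, and gives
\begin{equation}\label{graded}
\varphi(A\cap B_i)-\varphi(A\cap B_{i-1})\geqslant\dim T_i|_{A_i}\geqslant\mu_i\bigl(\varphi(B_i)-\varphi(B_{i-1})\bigr).
\end{equation}
Put $\mu_0=1$, $\mu_{l+1}=0$, and $p_i=\mu_i-\mu_{i+1}$ for $0\leqslant i\leqslant l$. Then $p_i\geqslant0$, $\sum p_i=1$, and $\sum p_ik_i=j$. Summing \eqref{graded}, and then using that $T$ is balanced and Lemma~\ref{convex}, we get
\begin{equation}\label{jensen}
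\sigma(A)\geqslant\sum_ip_i\varphi(B_i)-h(j)\geqslant\sum_ip_ih(k_i)-h(j)\geqslant\sum_ip_ik_i^2-j^2.
\end{equation}
Now $\sum p_ik_i^2=\sum j_i(k_i+k_{i-1})$ and $j^2=\sum j_i(t_i+t_{i-1})$. The right side of \eqref{jensen} therefore equals $\sum j_i(b_i+b_{i-1})$, which is at least $\dim\Gamma$ by \eqref{cell}.

Suppose $\sigma(A)=\dim\Gamma>0$. Then \eqref{cell}, \eqref{graded} and \eqref{jensen} are equalities, and $j_ib_{i-1}=0$ for all $i$. Choose $i$ with $j_ib_i>0$. Then $b_{i-1}=0$, and $j_{i'}=0$ for $i'>i$. Thus $B_{i-1}\subsetneq A\subsetneq B_i$. As $\dim\Gamma=j_ib_i$, the family $\Gamma$ contains every $j$-dimensional subspace between $B_{i-1}$ and $B_i$. The nonzero weights are $p_{i-1}=1-\mu_i$ and $p_i=\mu_i$. By equality in \eqref{jensen}, the spaces $B_{i-1}$ and $B_i$ are tight, and the function of Lemma~\ref{convex} is affine on $[k_{i-1},k_i]$. By equality in \eqref{graded} and Lemma~\ref{average}, we have $T_i=\Hom(B_i/B_{i-1},Q_0)$. Between $B_{i-1}$ and $B_i$, the function $\varphi$ is then an affine function of the dimension. Since $h$ is strictly convex, no tight subspace lies strictly between them. So $(B_{i-1},B_i)$ is an exceptional step.
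\end{proof}

For a balanced $T$ we always write $(F,W)$ for the last step, so $F$ is the largest tight subspace other than $W$, and we put $U\colonequals F^\perp$.

\begin{corollary}\label{inside-F}
Suppose the last step is not exceptional. If $\sigma(A)=\dim\Gamma$ in Proposition~\ref{key}, then either $\Gamma=\{W\}$ or every member of $\Gamma$ lies in $F$. \qed
\end{corollary}

\section{The Jacobian determinant}\label{S:jacobian}

Let $T$ be balanced. For $g\in L$, let $\Delta(g)$ be the determinant of $g\colon T\to E(W)$ in some fixed bases. It factors, up to a constant, as $\Delta=\Delta_1\Delta_2$, where $\Delta_1$ and $\Delta_2$ are the determinants of the induced maps
\[T|_F\to E(F)\qquad\text{and}\qquad T^F\to\ideal{U}.\]
When $g$ has corank one on $T$, we write $v\in T$ for a generator of the kernel and $\xi\in E(W)^*$ for a nonzero functional vanishing on the image. The differential of $\Delta$ at such a point is a nonzero multiple of
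\begin{equation}\label{differential}
g'\longmapsto\xi(g'\cdot v).
\end{equation}
The \slantsf{support} of a functional $\xi\in E(W)^*$ is the subspace $A\subset W$ defined by $A^\perp=\{u\in W^*:\xi(\ideal{u})=0\}$. A functional with support $A$ comes from $E(A)^*$. The next count extends to arbitrary $T$ the kind of count made by Debarre and Manivel \cite[Section~2]{DM} for the Grassmannian.

\begin{lemma}\label{corank}
The polynomial $\Delta$ is nonzero, and a general point $g$ of any component of $\{\Delta=0\}$ has corank one. Suppose moreover that the last step is not exceptional and that $\Delta_1$ does not vanish on the component. Then $\ker v=F$, and $\xi$ is a general element of $E(W)^*$ up to scaling.
\end{lemma}
\begin{proof}
Partition the Grassmannians of $W$ into finitely many irreducible locally closed sets $\Gamma$ on which $\sigma$ is constant. Let the members $A$ of $\Gamma$ have dimension $j$.

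If $\xi$ has support $A$ and $w\in T$, then by \eqref{Lv} the functional $g\mapsto\xi(g\cdot w)$ is zero exactly when $w|_A=0$. So the equation $\xi(g\cdot T)=0$ imposes $\varphi(A)$ independent conditions on $g$. The pairs $([\xi],g)$ that satisfy it and have support in $\Gamma$ form a set $Z_\Gamma$ of dimension at most
\[\dim\Gamma+h(j)-1+\dim L-\varphi(A)=\dim L-1-(\sigma(A)-\dim\Gamma).\]
This is at most $\dim L-1$ by Proposition~\ref{key}. The union of the $Z_\Gamma$ maps onto $\{\Delta=0\}$, and its fiber over a point of corank $c$ is $\PP^{c-1}$. This proves the first sentence.

Next consider the pairs $([v],g)$ with $v\in T$, $\ker v\in\Gamma$ and $g\cdot v=0$. We have $\dim T^A=h(k)-h(j)-\sigma(A)$, and by \eqref{Lv} each $v$ imposes $h(k)-h(j)$ conditions on $g$. So these pairs also form a set of dimension at most $\dim L-1-(\sigma(A)-\dim\Gamma)$.

Consequently, at a general point of a component, both $\ker v$ and the support of $\xi$ lie in strata with $\sigma=\dim\Gamma$. If $\Delta_1(g)\neq0$, then $F\subset\ker v\neq W$, and the support of $\xi$ is not contained in $F$. Corollary~\ref{inside-F} now shows that $\ker v=F$ and that $\xi$ has support $W$. The set $Z_{\{W\}}$ is a vector bundle of dimension $\dim L-1$ over an open subset of $\PP(E(W)^*)$. It is irreducible and dominates the component, so $\xi$ is general.
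\end{proof}

Before going on we record what this means for $Y$. Let $W$ be a generic point of $Y$, let $T=T_WY$, and let $A\subset W$ have dimension $j$. All points of the locus of $W$ over $A$ contain $A$, so the tangent space of this locus at $W$ lies in $T^A$. Therefore
\begin{equation}\label{tangent-bound}
\td(W/A)\leqslant\dim T^A=h(k)-h(j)-\sigma(A).
\end{equation}

\begin{proposition}\label{criterion}
An integral closed $Y\subset\G(r,n)$ of dimension $h(k)$ is a Fano family if and only if its tangent space at a generic point is balanced. If at some smooth point $W\in Y$ we have $\sigma(A)>0$ for all $0\neq A\subsetneq W$, then $Y$ is a Fano family and is not decomposable.
\end{proposition}
\begin{proof}
We saw that $T$ is balanced if some $g$ is bijective on it, and Lemma~\ref{corank} gives the converse. The hypothesis of the second sentence is open on the smooth locus of $Y$, because Grassmannians are proper. So it holds at a generic $W$. If $Y$ were decomposable and $A\subset W$ were a member of $Y_0$ of dimension $j$, then $\td(W/A)\geqslant h(k)-h(j)$. By \eqref{tangent-bound} this gives $\sigma(A)\leqslant0$, a contradiction.
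\end{proof}

If the last step is exceptional, then $T^F=U\otimes Q_0$, and $g\cdot T^F=U\cdot g(Q_0)$. In this case we need two explicit choices $P,P^\circ\subset E'(W)$ for $g(Q_0)$. Pick a basis $u_1,\dots,u_a$ of $U$ and a complement $C$ of $U$ in $W^*$. For $[d]=(3)$ put
\[P=\Span(u_1^2,u_2^2),\qquad P^\circ=\Span(u_1^2,u_1u_2).\]
For $[d]=(2,2)$ and $1\leqslant b\leqslant a$, let $P_b\subset W^*\oplus W^*$ be spanned by the $b+1$ vectors
\[(u_1,0),\ (u_2,u_1),\ \dots,\ (u_b,u_{b-1}),\ (0,u_b),\]
and put
\[P=P_a\oplus C^{\oplus2},\qquad P^\circ=P_{a-1}\oplus\Span((u_a,0))\oplus C^{\oplus2}.\]
In both cases $\dim P=\dim P^\circ=\dim Q_0$.

\begin{lemma}\label{explicit}
Suppose the last step is exceptional. If $g(Q_0)=P$, then $\Delta_2(g)\neq0$. If $g(Q_0)=P^\circ$, then $g\colon T^F\to\ideal{U}$ has corank one, and its kernel vector $v$ satisfies $g\cdot T^F+\ideal{U_v^2}=\ideal{U}$.
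\end{lemma}
\begin{proof}
For $[d]=(3)$ this is immediate; for $P^\circ$ we have $U_v=W^*$. Let $[d]=(2,2)$. Modulo the products of $u_1,\dots,u_b$ with $P_b$, the vector $(u_iu_l,0)$ with $i,l\leqslant b$ is zero if $l=1$ or $i=b$. Otherwise
\[(u_iu_l,0)\equiv-(0,u_iu_{l-1})\equiv(u_{i+1}u_{l-1},0).\]
So these products span all the $(u_iu_l,0)$, and hence all pairs of quadrics in $u_1,\dots,u_b$. It follows that $U\cdot P=\ideal{U}$, and that $U\cdot P^\circ$ is spanned by all monomial vectors of $\ideal{U}$ except $(0,u_a^2)$. For $P^\circ$ the kernel is given by the relation $u_a(u_1,0)=u_1(u_a,0)$, so $u_a\in U_v$.
\end{proof}

We can now choose the component of the ramification divisor.

\begin{lemma}\label{divisor}
There is a component $J$ of $\{\Delta_2=0\}$ whose general point $g$ has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The corank of $g$ on $T$ is one, $\Delta_1(g)\neq0$, and $\xi(\ideal{U_v^2})\neq0$.
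\item If the last step is not exceptional, then $U_v=U$, the support of $\xi$ is $W$, and $\xi(\ideal{uU})\neq0$ for every nonzero $u\in U$. If in addition some $d_i\geqslant3$, then $\xi(\ideal{U^3})\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $g|_F\in\Hom(Q,E'(F))$ for the restriction of $g$. The polynomial $\Delta_1$, and hence each of its factors, depends only on $g|_F$.

Suppose the last step is not exceptional. Every value of $g|_F$ is attained by a $g$ whose values are polynomials in a fixed complement of $U$. For such a $g$ the elements of $g\cdot T^F$ are linear in $U$, so $\Delta_2(g)=0$. Since $\Delta_2\neq0$, it has an irreducible factor that is not a function of $g|_F$. Let $J$ be the zero set of this factor. Then $\Delta_1$ does not vanish on $J$, so by Lemma~\ref{corank} we have $U_v=U$ and $\xi$ is general. The remaining conditions on $\xi$ are open. To see that they can be met, extend a basis of $U$ to a basis of $W^*$, and let $\xi$ add up the coefficients of all pure powers in all entries.

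Suppose the last step is exceptional. Take $g_0$ with $g_0(Q_0)=P^\circ$, and let $v_0$ and $\xi_0$ describe the kernel and image of $g_0\colon T^F\to\ideal{U}$. The differential of $\Delta_2$ at $g_0$ is a nonzero multiple of $g'\mapsto\xi_0(g'\cdot v_0)$. As $g'$ ranges over the elements with $g'|_F=0$, the products $g'\cdot v_0$ fill $\ideal{UU_{v_0}}\supset\ideal{U_{v_0}^2}$. By Lemma~\ref{explicit}, the differential is nonzero on some such $g'$. Hence $g_0$ lies on a unique component $J$ of $\{\Delta_2=0\}$, and the equation of $J$ is not a function of $g|_F$. So a general $g\in J$ has $\Delta_1(g)\neq0$, which implies $v\in T^F$ and $\xi(\ideal{U})\neq0$. The equality $g\cdot T^F+\ideal{U_v^2}=\ideal{U}$ persists near $g_0$ in $J$, and so $\xi(\ideal{U_v^2})\neq0$.
\end{proof}

\section{Double transitivity}\label{S:double}

Let $Y$ be a Fano family. For the Grassmannian, double transitivity is deduced in \cite[Section~4]{HK} from the disjointness of the solutions. We take the same route, so we must find out when two solutions can meet.

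In the next three statements $f\in M$ is generic, $W\neq W'$ are solutions of $f$, and $A=W\cap W'$ has dimension $j>0$. Both $(W,f)$ and $(W',f)$ are generic in $I_Y$. So $W$ and $W'$ are generic in $Y$, and the tangent spaces $T$ and $T'$ at these points are balanced. Put $\varepsilon=\td(A/W)$.

\begin{lemma}\label{pair}
We have
\[\sigma(A)=\varepsilon=\td(A/W'),\qquad\td(W/W',A)=\td(W/A)=\dim T^A,\qquad\td(A)=\varepsilon+\varphi(A).\]
\end{lemma}
\begin{proof}
Put $\varepsilon'=\td(A/W')$, and let $\sigma'$ be the function attached to $T'$. Since the generic point $f$ lies in $M_{W,W'}$, we have $\td(W,W')\geqslant2h(k)-h(j)$. On the other hand, \eqref{tangent-bound} gives
\begin{align*}
\td(W,W')=h(k)+\varepsilon'+\td(W/W',A)&\leqslant h(k)+\varepsilon'+\td(W/A)\\
&\leqslant2h(k)-h(j)+\varepsilon'-\sigma(A).
\end{align*}
So $\sigma(A)\leqslant\varepsilon'$, and symmetrically $\sigma'(A)\leqslant\varepsilon$. Proposition~\ref{key}, applied to the loci of $A$ over $W$ and over $W'$, yields $\varepsilon\leqslant\sigma(A)\leqslant\varepsilon'\leqslant\sigma'(A)\leqslant\varepsilon$. Hence all these inequalities are equalities. Finally, $\td(A)=h(k)+\varepsilon-\td(W/A)=\varepsilon+\varphi(A)$.
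\end{proof}

\begin{lemma}\label{common}
The spaces $T$ and $T'$ have the same image $\overline T$ in $\Hom(A,V/(W+W'))$, and $\overline T$ is balanced.
\end{lemma}
\begin{proof}
Deform $f$ to first order in a direction $\dot f\in M$. The two solutions move with velocities $w\in T$ and $w'\in T'$, where $w$ is determined by $g_f\cdot w=-\dot f|_W$, and similarly for $w'$. Every element of $T$, and every element of $T'$, occurs in this way. Since $f$ is generic, the intersection of the two solutions is a subbundle over an \'etale neighborhood of $f$. Its velocity agrees with $w$ modulo $W$ and with $w'$ modulo $W'$. So $w$ and $w'$ have the same image $\overline w$, which proves the first claim.

Since $f$ vanishes on $W'$, the restriction $(g_f\cdot w)|_A$ depends only on $\overline w$, by \eqref{Lprime}. Thus $g_f$ induces a surjection $\overline T\to E(A)$. If $(g_f\cdot w)|_A=0$, we can choose $\dot f$ with $\dot f|_W=-g_f\cdot w$ and $\dot f|_{W'}=0$. Then $w'=0$, so $\overline w=0$. The surjection is therefore bijective, and $\overline T$ is balanced.
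\end{proof}

\begin{proposition}\label{crossing}
In this situation $Y$ is classical or decomposable.
\end{proposition}
\begin{proof}
If some $0\neq B\subsetneq W$ has $\td(B)\leqslant h(\dim B)$, then $Y$ is decomposable: take $Y_0$ to be the locus of $B$ over $K$, and specialize. If $\varepsilon=0$, Lemma~\ref{pair} shows that $B=A$ works.

Suppose $\varepsilon>0$. By Proposition~\ref{key}, the space $A$ is generic over $W$ among the $j$-dimensional subspaces between the two terms of an exceptional step $(F_1,F_2)$ of $T$. The same holds for an exceptional step $(F_1',F_2')$ of $T'$. The tight subspaces of $T$ and $T'$ have the same dimensions, since $W$ and $W'$ are both generic. Hence $\dim F_i=\dim F_i'$.

We claim that every point $x$ that is algebraic over both $K(W)$ and $K(W')$ satisfies
\begin{equation}\label{shared}
\td(x)\leqslant h(\dim F_1).
\end{equation}
The locus $\Phi$ of $W$ over $x$ contains the locus of $W$ over $(W',A)$, whose tangent space at $W$ is $T^A$ by Lemma~\ref{pair}. The space $T_W\Phi$ is defined over $\overline{K(W)}$. So it contains $T^B$ for every conjugate $B$ of $A$ over this field. These spaces span $T^{F_1}$, because $T^B/T^{F_2}=\Hom(F_2/B,Q_0)$ and the conjugates $B$ intersect in $F_1$. Thus $\td(W/x)\geqslant h(k)-h(\dim F_1)$, which is \eqref{shared}.

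\emph{Case 1: $F_1\neq0$.} The space $\overline T$ is balanced, and $\overline T|_{F_1}$ is a quotient of $T|_{F_1}$. So $F_1$ is tight for $\overline T$, and so is $F_1'$. Lemma~\ref{chain} gives $F_1=F_1'$. By \eqref{shared} with $x=F_1$, the family $Y$ is decomposable.

\emph{Case 2: $F_1=0$ and $F_2\neq W$.} Let $S\subset\Hom(F_2,V/F_2)$ be the tangent space at $F_2$ to the locus of $F_2$ over $K$, and put $\mu=j/\dim F_2$. As in \eqref{tangent-bound}, we have $\td(F_2/A)\leqslant\dim S^A$. Using Lemma~\ref{average}, we get
\[\td(A)=\td(F_2)+\varepsilon-\td(F_2/A)\geqslant\varepsilon+\dim S|_A\geqslant\varepsilon+\mu\td(F_2).\]
By Lemma~\ref{pair}, $\td(A)=\varepsilon+j\dim Q_0=\varepsilon+\mu h(\dim F_2)$. So $\td(F_2)\leqslant h(\dim F_2)$, and $Y$ is decomposable.

\emph{Case 3: $F_1=0$ and $F_2=W$.} Now $T=\Hom(W,\Pi/W)$ and $T'=\Hom(W',\Pi'/W')$, where $\Pi,\Pi'\subset V$ have dimension $2k+1$ if $[d]=(2,2)$ and dimension $4$ if $[d]=(3)$. The space $\overline T=\Hom(A,(\Pi+W')/(W+W'))$ has dimension $h(j)$. Hence
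\[\dim(\Pi+W')=2k-j+h(j)/j=\dim\Pi.\]
So $W'\subset\Pi$, and likewise $W\subset\Pi'$. Lemma~\ref{common} then gives $\Pi=\Pi'$. By \eqref{shared}, the space $\Pi$ is defined over $K$. Thus $Y$ lies in the Grassmannian of $\Pi$, and equals it by dimension. So $Y$ is classical.
\end{proof}

\begin{theorem}\label{2-trans}
Suppose the Fano family $Y$ is neither classical nor decomposable. Then distinct solutions of a generic $f$ have zero intersection, and $G_Y$ is transitive on ordered pairs of distinct solutions.
\end{theorem}
\begin{proof}
The first claim is Proposition~\ref{crossing}. The triples $(W,W',f)$ with $W\cap W'=0$ and $f\in M_{W,W'}$ form a vector bundle over an open subset of $Y\times Y$. This variety is irreducible, which gives the second claim.
\end{proof}

\section{Transpositions}\label{S:transposition}

Let $Y$ be any Fano family, let $W\in Y$ be generic, and let $T=T_WY$. Let $J\subset L$ be the hypersurface given by Lemma~\ref{divisor} over $\overline{K(W)}$. Throughout this section $f$ is a generic point, over $\overline{K(W)}$, of the preimage of $J$ in $M_W$. Thus $\td(W,f)=\dim M-1$. We write $g=g_f$, and $v$ and $\xi$ are as in Lemma~\ref{divisor}.

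\begin{lemma}\label{double-point}
The fiber $\pi^{-1}(f)$ is finite and has length two at $W$. In particular $\td(f)=\dim M-1$ and $N(Y)\geqslant2$.
\end{lemma}
\begin{proof}
Choose a splitting $V=W\oplus Q$ over $K(W)$, and use $\Hom(W,Q)$ as a chart of the Grassmannian. Let $f^{(2)}$ be the part of $f$ of degree two in the coordinates on $Q$. The tangent space of the fiber at $W$ is spanned by $v$. If the length were not two, the fiber would contain an arc $\tau v+\tau^2v_2$ modulo $\tau^3$. The coefficient of $\tau^2$ in the equations would give
\[\xi(g\cdot v_2)+\xi\bigl(f^{(2)}(v)\bigr)=0.\]
Since the arc lies in $Y$, the vector $v_2$ is determined modulo $T$ by $v$. So the first term does not depend on $f^{(2)}$. As $f^{(2)}$ varies, $f^{(2)}(v)$ fills $\ideal{U_v^2}$, so the second term is a nonzero linear function of $f^{(2)}$ by Lemma~\ref{divisor}(a). This is impossible, because $f^{(2)}$ is generic over $(W,g)$.

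Thus $W$ is an isolated solution of length two, and $\td(f)=\dim M-1$. For any solution $W'$, the point $(W',f)$ is not generic in $I_Y$, so $\td(W',f)\leqslant\dim M-1$. Hence every solution is algebraic over $K(f)$, and the fiber is finite. Lemma~\ref{henselian} gives $N(Y)\geqslant2$.
\end{proof}

\begin{theorem}\label{transposition}
Suppose that the last step of $T$ is not exceptional, or that distinct solutions of a generic element of $M$ have zero intersection. Then every solution $W'\neq W$ of $f$ is simple. Consequently $G_Y$ contains a transposition.
\end{theorem}
\begin{proof}
The last sentence follows from the first by Lemmas~\ref{henselian} and~\ref{double-point}. Suppose $W'\neq W$ is a solution that is not simple. Put
\[A=W\cap W',\qquad U'=A^\perp\subset W^*,\qquad Q'=(W+W')/W,\qquad e=\dim U'=\dim Q'\geqslant1.\]
Let $M'=M_{W,W'}$, with image $L'\subset L$ as in \eqref{Lprime}. Let $H\subset M'$ be the locus of $f$ over $(W,W')$. It maps into $J$.

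Let $\tilde f$ be a generic point of $M'$ over $(W,W')$. Its fiber is finite, because that of $f$ is. So $W$ and $W'$ are algebraic over both $K(f)$ and $K(\tilde f)$, and
\[\dim M'-\dim H=\td(\tilde f)-\td(f)\leqslant1.\]
This leaves two possibilities.
\begin{enumerate}[label=(\Roman*)]
\item We have $H=M'$.
\item The locus $H$ is a hypersurface in $M'$, and $W,W'$ are solutions of the generic point $\tilde f$ of $M$.
\end{enumerate}
In case (II), the point $W'$ is a simple solution of $\tilde f$. So $Y$ is smooth at $W'$, and the Jacobian determinant at $W'$ is a nonzero polynomial on $M'$. It vanishes at $f$, so $H$ is a component of its zero set. Therefore $H$ is invariant under translation by the space $M''\subset M'$ of tuples vanishing to order two along $W'$. This space contains every tuple whose entries lie in the ideal generated by the products
\begin{equation}\label{products}
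xx'y\qquad\text{and}\qquad xz,
\end{equation}
where the linear forms $x,x'$ vanish on $W'$, $y$ vanishes on $W$, and $z$ vanishes on $W+W'$. The restrictions $x|_W$ fill $U'$.

\emph{Suppose first that the last step is not exceptional.} We use Lemma~\ref{divisor}(b) throughout; in particular $U_v=U$. Let $\overline v\colon W\to Q/Q'$ be induced by $v$. We claim that $\overline v=0$, and that in case (II) all $d_i$ equal $2$.

In case (I), $\Delta$ vanishes on $L'$, and hence so does the functional \eqref{differential}. Since $L'$ contains every $g'$ that vanishes on $Q'$, we get $\xi(\ideal{U_{\overline v}})=0$. As $\xi$ has support $W$, this gives $\overline v=0$.

In case (II), Lemma~\ref{pair} and Corollary~\ref{inside-F} give $A\subset F$, so $U\subset U'$. The functional \eqref{differential} vanishes on the image of $M''$. Applying it to the tuples built from \eqref{products}, we get
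\[\xi(\ideal{U'U'U})=0,\qquad\xi(\ideal{U'U_{\overline v}})=0.\]
The first equation implies $\xi(\ideal{U^3})=0$, so all $d_i$ equal $2$. Since $U_{\overline v}\subset U\subset U'$, the second implies $\overline v=0$. This proves the claim.

Put $a=\dim U$. Consider the set of $g'\in L'$ that annihilate some $w\in U\otimes Q'$ with $U_w=U$. It is defined over $\overline{K(W,W')}$ and contains $g$ by the claim, so its closure contains the image of $H$. For each such $w$ we have $L'\cdot w=\ideal{UU'}$, and $w$ depends on at most $ae-1$ parameters up to scaling. Hence
\begin{equation}\label{count}
\dim M'-\dim H\geqslant\dim\ideal{UU'}-ae+1.
\end{equation}
Choose a basis of $W^*$ containing bases of $U$ and $U'$. If some $d_i\geqslant3$, the monomials $u^{d_i-1}u'$, for basis vectors $u\in U$ and $u'\in U'$, are distinct. The right side of \eqref{count} is then positive, although we are in case (I). If all $d_i$ equal $2$, then $s\geqslant2$. With $c=\dim(U\cap U')\leqslant\min(a,e)$ we have
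\[\dim\ideal{UU'}=s\left(ae-\binom c2\right)>ae.\]
The right side of \eqref{count} is then at least $2$, which rules out both cases.

\emph{Suppose now that the last step is exceptional.} In case (I), $\Delta_2$ vanishes on $L'$. In the construction before Lemma~\ref{explicit}, let $u_1,\dots,u_c$ be a basis of $U\cap U'$, and let $C$ contain a complement of $U\cap U'$ in $U'$. Then the elements of $P$ that vanish on $A$ form a space of dimension at least $e$. Indeed, for $[d]=(3)$ they include $u_1^2,\dots,u_e^2$. For $[d]=(2,2)$ they include the first $c$ generators of $P_a$ and the space $(C\cap U')^{\oplus2}$. Since $\dim(Q_0\cap Q')\leqslant e$, some isomorphism $Q_0\to P$ sends $Q_0\cap Q'$ to elements vanishing on $A$. It extends to an element of $L'$, at which $\Delta_2\neq0$ by Lemma~\ref{explicit}. This is a contradiction.

In case (II), the hypothesis of the theorem gives $A=0$. So $L'=L$, and $H$ is the whole preimage of $J$ in $M'$, since that preimage is an irreducible hypersurface. Therefore $J$ is invariant under translation by the image of $M''$. If $[d]=(3)$, the products $xx'y$ show that this image is all of $L$, which is absurd. If $[d]=(2,2)$, the products $xz$ show that it contains $\lambda\otimes E'(W)$ for every $\lambda\in Q^*$ vanishing on $Q'$. Since $\dim Q_0>k=\dim Q'$, we can take $\lambda$ nonzero on $Q_0$. The stabilizer of $Q_0$ in $\GL(Q)$ is connected and preserves $\{\Delta_2=0\}$, so it preserves $J$. The orbit of $\lambda$ under this group spans $Q^*$. So $J$ is again invariant under all translations of $L$, a contradiction.
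\end{proof}

\section{Main Theorem}\label{S:main}

It remains to study decomposable families. Some care is needed in positive characteristic, where $Y_0$ is not obviously a Fano family.

\begin{lemma}\label{decomposable}
Let $Y$ be a Fano family that is decomposable by means of $Y_0$. Then $Y_0$ is a Fano family. A generic $W\in Y$ contains a unique member $A$ of $Y_0$, this member is tight, and $W\mapsto A$ is a dominant rational map $\rho\colon Y\dashrightarrow Y_0$. The fibers of $\rho$ divide the solutions of a generic $f$ into $N(Y_0)\geqslant2$ blocks of size at least two.
\end{lemma}
\begin{proof}
Let $A\subset W$ be a member of $Y_0$, of dimension $j$. Since $\td(A)\leqslant h(j)$, inequality \eqref{tangent-bound} forces $\sigma(A)=0$, $\td(A)=h(j)$, and $\td(W/A)=\dim T^A$. So $A$ is generic in $Y_0$, and it is unique by Lemma~\ref{chain}.

Let $T_0=T_AY_0$. For $\alpha\in T_0$ write $\overline\alpha$ for its image in $\Hom(A,V/W)$. Let $Y_1$ be the locus of $(W,A)$ over $K$. Its tangent space $T_1$ at $(W,A)$ has dimension $h(k)$ and consists of pairs $(w,\alpha)\in T\oplus T_0$ with $w|_A=\overline\alpha$. The kernel of $T_1\to T_0$ lies in $T^A$, so this map is onto by dimension. Hence $\overline\alpha\in T|_A$ for all $\alpha\in T_0$.

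We claim that $\alpha\mapsto\overline\alpha$ is injective. Suppose $\overline\alpha=0$, so that $\alpha$ is a map $A\to W/A$, say of rank $b$. Put $A^-=\ker\alpha$, and define $A^+\subset W$ by $A^+/A=\im\alpha$. Let $W$ move in its locus over $A$, which has tangent space $T^A$. The map $T_0\to\Hom(A,V/W)$ has constant rank near the generic point of this locus. So its derivative in any direction $w\in T^A$ sends its kernel into its image, which gives $w\circ\alpha\in T|_A$. The maps $w\circ\alpha$ vanish on $A^-$ and form a space isomorphic to $T^A|_{A^+}$. Hence
\[\varphi(A^+)-\varphi(A)\leqslant\varphi(A)-\varphi(A^-).\]
This implies $h(j+b)+h(j-b)\leqslant2h(j)$, so $b=0$ as claimed.

It follows that $T_1\to T$ is injective. So $Y_1\to Y$ is separable and generically injective, hence birational, and this defines $\rho$. It also follows that $T_0\simeq T|_A$. For $f\in M_W$, the Jacobian of the problem $Y_0$ at $A$ is therefore $g_f\colon T|_A\to E(A)$. Since $A\subset F$, it is bijective whenever $\Delta_1(g_f)\neq0$. In particular $Y_0$ is a Fano family.

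The map $\rho$ induces a dominant rational map $I_Y\dashrightarrow I_{Y_0}$ over $M$. This gives $N(Y_0)$ blocks of equal size, and $N(Y_0)\geqslant2$ by Lemma~\ref{double-point}. Finally, take $(W,f)$ as in Section~\ref{S:transposition}. Then $\Delta_1(g_f)\neq0$, so $A$ is a simple solution of $f$. The component of degree two in Lemma~\ref{henselian} thus maps to a component of degree one. So the blocks have size at least two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose $Y$ is neither classical nor decomposable. By Theorems~\ref{2-trans} and~\ref{transposition}, the group $G_Y$ is doubly transitive and contains a transposition, so it is $S_{N(Y)}$. If $Y$ is decomposable, then $G_Y$ is imprimitive by Lemma~\ref{decomposable}.

If $Y$ is the Grassmannian of a linear subspace, then $\varphi(A)=jh(k)/k$ for every $A\subset W$ of dimension $j$. By Lemma~\ref{convex} and Proposition~\ref{criterion}, such a $Y$ is a Fano family and is not decomposable. This applies to the classical families, whose groups are computed in Theorem~\ref{weyl} below. Those groups are not full symmetric groups, so the three cases exclude one another.
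\end{proof}

\begin{proof}[Proof of Corollaries~\ref{grassmannian} and~\ref{ambient}]
We have just checked that the Grassmannian is an indecomposable Fano family, which gives Corollary~\ref{grassmannian}. For Corollary~\ref{ambient} it suffices, in the same way, to find a smooth point $W\in Y$ at which $\varphi(A)/\dim A\geqslant\varphi(W)/k$ for all nonzero $A\subset W$.

In case (1), take any $W$. By \eqref{submodular}, the nonzero subspaces that minimize $\varphi(A)/\dim A$ are closed under sums. The largest of them is invariant under the stabilizer, so it is $W$.

In case (2), take the given line. Its normal bundle $\mathcal N$ in $X$ embeds in $\calO(1)^{n-1}$, so it is a sum of copies of $\calO$ and $\calO(1)$. Hence $Y$ is smooth there, with $T=H^0(\mathcal N)$. For $\dim A=1$ we get $\varphi(A)=\operatorname{rank}\mathcal N\geqslant\frac12\dim T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{wreath}]
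Here $F\neq0$ and $[d]\neq(2,2)$, so the last step is not exceptional. By Theorem~\ref{transposition}, $G_Y$ contains a transposition. The blocks have size at least two, so it exchanges two members of one block.

Let $W\neq W'$ be solutions of a generic $f$ with $\rho(W)=\rho(W')=A$, and let $B=W\cap W'\supset A$. If $\td(B/W)>0$, then by Lemma~\ref{pair} and Proposition~\ref{key} the space $B$ lies strictly inside an exceptional step. This forces $[d]=(3)$ and $\dim B=1$, so $B=A$, contradicting $\td(A/W)=0$. Hence $\td(B/W)=0$, and Lemma~\ref{pair} gives $\td(B)=h(\dim B)$. By the maximality of $m$ we have $B=A$.

By Lemma~\ref{pair} again, $W$ and $W'$ are independent generic points of the fiber of $\rho$ over $A$. Counting dimensions, $f$ is generic in $M_{W,W'}$ over $(W,W')$. Since the fiber is irreducible, all such triples $(W,W',f)$ are conjugate over $K$. So $G_Y$ is transitive on ordered pairs of distinct solutions lying in a common block. It therefore contains the symmetric group of each block, and it acts on the set of blocks as $G_{Y_0}$.
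\end{proof}

\begin{example}\label{schubert}
Fix a complete flag $V_\bullet$ in $V$ and integers $0\leqslant\lambda_1\leqslant\dots\leqslant\lambda_k\leqslant n-r$ with sum $h(k)$. Let $Y$ be the Schubert variety defined by $\dim(W\cap V_{\lambda_i+i})\geqslant i$ for all $i$. At a generic point, $T$ consists of the maps that send each $W\cap V_{\lambda_i+i}$ into the image of $V_{\lambda_i+i}$. The minimum of $\varphi$ on $j$-dimensional subspaces is therefore $\lambda_1+\dots+\lambda_j$. So $Y$ is a Fano family if and only if
\[\lambda_1+\dots+\lambda_j\geqslant h(j)\qquad\text{for }1\leqslant j\leqslant k.\]
Each equality with $j<k$ gives a map $W\mapsto W\cap V_{\lambda_j+j}$, with irreducible generic fiber, to a smaller Fano family of the same kind. Thus for $[d]\neq(2),(2,2)$ the group $G_Y$ is an iterated wreath product with one factor for each equality. All factors are symmetric groups, except that the outermost one is $W(E_6)$ when $[d]=(3)$ and $\lambda_1=\lambda_2=2$.
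\end{example}

\section{Cubic surfaces and intersections of two quadrics}\label{S:classical}

We finish with the classical families. The result for cubic surfaces is well known, and the result for two quadrics in characteristic different from $2$ is \cite[Theorem~1.2]{HK}. The geometry of the planes on two quadrics in characteristic $2$ is studied in \cite{DD}. The following argument does not depend on the characteristic.

\begin{theorem}\label{weyl}
If $Y$ is classical, then $G_Y=W(E_6)$ for $[d]=(3)$, and $G_Y=W(D_{2k+1})$ for $[d]=(2,2)$.
\end{theorem}
\begin{proof}
We may assume that $Y=\G(r,n)$, so that $\pi$ is defined over $\Z$. It is generically \'etale in every characteristic by Proposition~\ref{criterion}. Hence it is finite \'etale over an open subscheme of $M_\Z$ that meets every fiber over $\Spec\Z$. This subscheme is normal and connected. So $N(Y)$ does not depend on $K$, and $G_Y$ is a subgroup of the Galois group of the problem over $\mathbb{Q}(M)$.

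The latter group preserves the dimensions of the pairwise intersections of the solutions in characteristic zero. For the $27$ lines, the permutations with this property form $W(E_6)$, of order $51840$ \cite[Section~V.4]{Hartshorne}. For two quadrics there are $2^{2k}$ solutions, and such permutations form $W(D_{2k+1})$, of order $2^{2k}(2k+1)!$; see \cite[Chapter~3]{Reid} and \cite[Section~7]{HK}. It remains to bound $\#G_Y$ from below.

A general cubic surface, in any characteristic, has $51840$ ordered sextuples of disjoint lines, and each is the sextuple of exceptional curves of a morphism to $\PP^2$ \cite[Proposition~V.4.10 and Remark~V.4.10.1]{Hartshorne}. Surfaces with such a sextuple are parameterized by six general points of $\PP^2$ together with a basis of the cubics through them. This parameter space is irreducible, so $G_Y$ is transitive on the sextuples and $\#G_Y\geqslant51840$.

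Let $[d]=(2,2)$, let $(W,f)$ be generic in $I_Y$, and split $V=W\oplus Q$ over $K(W)$. Here $\dim Q=k+1$ and $g_f=(g_1,g_2)\colon Q\to W^*\oplus W^*$ is generic, hence injective. For $t=(t_1,t_2)$, the signed maximal minors of $t_1g_1+t_2g_2$ form a vector $q(t)$ in its kernel. They are a basis of the binary forms of degree $k$, since for a map with image $P_k$ (see Section~\ref{S:jacobian}) they are the monomials up to sign. So $t\mapsto q(t)$ embeds $\PP^1$ in $\PP(Q)$. Consider the binary form
\[R(t)=t_1f_1(q(t))+t_2f_2(q(t))\]
of degree $2k+1$. It depends linearly and surjectively on $f|_Q$, which is generic over $(W,g_f)$. So its Galois group over $K(W,f)$ is $S_{2k+1}$.

Let $t$ be a root of $R$. On the span of $W$ and $q(t)$ write $f_i=y\ell_i$, where $y$ is an equation of $W$. The linear form $t_1\ell_1+t_2\ell_2$ vanishes on $W$ and at $q(t)$, so it is zero. Since $g_f$ is injective, $\ell_1$ and $\ell_2$ do not both vanish on $W$. Hence $W_t\colonequals\{\ell_1=\ell_2=0\}$ is a solution different from $W$. The space $W+W_t$ determines the line spanned by $q(t)$, and so determines $t\in\PP^1$. Thus $t\mapsto W_t$ is a Galois-equivariant injection. The stabilizer of $W$ in $G_Y$ therefore surjects onto $S_{2k+1}$, and $\#G_Y\geqslant2^{2k}(2k+1)!$.
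\end{proof}

\end{document}
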